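\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\DD}{\mathbb{D}}

\title[Width and the longest shortest fence]{The width of convex bodies and the longest shortest fence in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp width-volume inequality for convex bodies in $\R^3$: among smooth strictly convex bodies of given volume, the ball is the unique one whose smallest embedded free boundary minimal disk has the largest area. As a consequence, we solve the longest shortest fence problem in dimension three. Namely, every convex body other than a ball can be cut into two parts of equal volume with less area than the ball of the same volume. The proof evolves the boundary by mean curvature flow. It combines the foliations that come from free boundary flow with surgery with a new sharp estimate for free boundary minimal disks of index one.
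\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Min-max theory and geometric flows have produced a rich existence theory for free boundary minimal disks in convex bodies $D\subset\R^3$. Struwe \cite{Struwe} found a first solution, and Gr\"uter-Jost \cite{GJ} found an embedded one. Haslhofer \cite{H} constructed a flow with surgery for mean-convex surfaces with free boundary. Haslhofer-Ketover \cite{HK} turned this flow into smooth foliations, and obtained a second disk, and generically a third. Recently, Sarnataro-Stryker-Wang-Zhou \cite{SSWZ} found three disks without any genericity assumption.\\

These results leave open how large the solutions can be. The area of the smallest one equals the width $W(D)$, which is the least possible maximal area in a sweepout of $D$ by disks (see Definition \ref{def_width}). Width-volume inequalities with nonsharp constants hold in great generality, see Guth \cite{Guth}. Our main result determines the sharp constant for convex bodies. Throughout, $R=R(D)$ denotes the radius of the ball with the same volume as $D$, so that $|D|=\tfrac{4\pi}{3}R^3$.

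\begin{theorem}[width-volume inequality]\label{thm_main}
Every smooth strictly convex body $D\subset\R^3$ satisfies
\begin{equation}
W(D)\leq \pi R^2,
\end{equation}
with equality if and only if $D$ is a ball. In particular, $D$ contains an embedded free boundary minimal disk of index one and area at most $\pi R^2$.
\end{theorem}

Theorem \ref{thm_main} settles a well-known isoperimetric problem in dimension three. For a convex body $D$ and $0<v<|D|$, let
\begin{equation}
I_D(v)=\inf\big\{ \mathrm{Per}(E;\mathrm{Int}(D)) \, : \, E\subset D,\ |E|=v\big\}.
\end{equation}
Thus $I_D(|D|/2)$ is the size of the smallest fence that bisects $D$. The longest shortest fence problem, which goes back to P\'olya \cite{Polya}, asks whether the ball maximizes this quantity among convex bodies of given volume. The planar case was solved by Esposito-Ferone-Kawohl-Nitsch-Trombetti \cite{EFKNT}. The problem is the half-volume case of the convex body isoperimetric conjecture, see \cite{Berry,WW}. To our knowledge it has remained open in all dimensions greater than two.

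\begin{theorem}[longest shortest fence]\label{thm_fence}
Every convex body $D\subset\R^3$ satisfies
\begin{equation}
I_D(|D|/2)\leq \pi R^2,
\end{equation}
with equality if and only if $D$ is a ball.
\end{theorem}

No smoothness or symmetry is assumed here. Both theorems come with an explicit stability estimate (see Theorem \ref{thm_quant} and \eqref{eq_profile}). It also follows that among convex bodies of given volume the ball has the largest relative Cheeger constant, which is the $L^1$-analogue of the Szeg\H{o}-Weinberger inequality (see Corollary \ref{cor_cheeger}).\\

The main new ingredient is the following estimate. Here, $H_{\partial D}$ is the sum of the principal curvatures of $\partial D$, so equality holds for the equatorial disks of a ball.

\begin{theorem}[boundary curvature estimate]\label{thm_key}
Let $D\subset\R^3$ be a smooth strictly convex body. Then every free boundary minimal disk $\Sigma\subset D$ of index one satisfies
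\begin{equation}
\int_{\partial\Sigma}H_{\partial D}\leq 4\pi .
\end{equation}
\end{theorem}

\begin{remark}
The planar analogue of Theorem \ref{thm_main} is false, as one sees from a slightly rounded equilateral triangle. Our proof uses in an essential way that the fences are two-dimensional. We do not settle the convex body isoperimetric conjecture for other volume fractions or in higher dimensions.
\end{remark}

To prove our results, we first use the foliations from \cite{HK} to show that the width is realized by a disk of index one, which is the unique largest slice of a sweepout. This step follows the scheme of Marques-Neves \cite{MN} and Haslhofer-Ketover \cite{HK}.

We then prove Theorem \ref{thm_key}. The integrand is the sum of the geodesic curvature of $\partial\Sigma$ and the boundary potential of the index form. Index one estimates for the second term were obtained by Mendes \cite{Mendes}. However, by Gauss-Bonnet the first term exceeds $2\pi$ by the area of the Gauss image, so the second term has to fall short of $2\pi$ by at least the same amount. To show this, we pull back the round metric by the Gauss map, as in Barbosa-do Carmo \cite{BdC}, and prove a sharp eigenvalue estimate by the conformal transplantation method of Szeg\H{o}, Weinstock and Bandle \cite{Szego,Weinstock,Bandle}.

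Finally, we let $\partial D$ evolve by mean curvature flow. The idea of tracking a width along a flow is due to Colding-Minicozzi \cite{CM_Ricci,CM_MCF}, and Marques-Neves \cite{MN} combined it with index one estimates to bound the width of three-spheres from above. In our setting, Theorem \ref{thm_key} shows that the width decreases at rate at most $4\pi$. By Urysohn's inequality, $\pi R^2$ decreases at rate at least $4\pi$. Since both quantities vanish at the extinction time, the width-volume inequality follows.

\bigskip

\section{Definitions and basic properties}

In this section, we fix our notation and state the results from the literature that we will use. A \emph{convex body} is a compact convex set with nonempty interior. We call it \emph{smooth strictly convex} if its boundary is smooth and has positive definite second fundamental form $\II$. Unless stated otherwise, $D\subset\R^3$ is such a body, and $N$ is its outward unit normal.

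By a \emph{disk} in $D$ we mean a smooth compact embedded disk $\Sigma\subset D$ with $\partial\Sigma=\Sigma\cap\partial D$ that meets $\partial D$ transversally. It divides $D$ into two closed \emph{sides}. It has \emph{free boundary} if it meets $\partial D$ orthogonally. We write $|\Sigma|$ for its area, $\nu$ for a unit normal, $A$ for its second fundamental form, and $\tau$ and $\eta$ for the unit tangent and the outward conormal of $\partial\Sigma$.

\begin{definition}[sweepout and width]\label{def_width}
A \emph{sweepout} of $D$ is a smooth family of disks $\{\Sigma_s\}_{s\in(-1,1)}$, together with a continuous choice of sides $K_s$, such that:
\begin{enumerate}
\item[(a)] $K_s$ for $s\to-1$, and $D\setminus K_s$ for $s\to 1$, converge in the Hausdorff sense to points of $\partial D$.
\item[(b)] $|\Sigma_s|\to 0$ for $s\to\pm1$.
\end{enumerate}
The \emph{width} of $D$ is $W(D)=\inf\,\max_s|\Sigma_s|$, where the infimum is taken over all sweepouts.
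\end{definition}

Slicing by parallel planes gives a sweepout, so
\begin{equation}\label{eq_trivial}
W(D)\leq \pi\,\mathrm{diam}(D)^2 .
\end{equation}
On the other hand, every sweepout contains a slice that bisects the volume, so $W(D)>0$ by the relative isoperimetric inequality.

The second variation of area at a free boundary minimal disk $\Sigma$ is given by
\begin{equation}\label{eq_Q}
Q(f)=\int_\Sigma \left(|\nabla f|^2-|A|^2f^2\right)-\int_{\partial\Sigma}\II(\nu,\nu)f^2 .
\end{equation}
The \emph{index} of $\Sigma$ is the number of negative eigenvalues of $Q$ with respect to the $L^2(\Sigma)$ inner product. Since $Q(1)<0$, the index is at least one. Thus $D$ contains no stable free boundary minimal disks. Of course, it contains no closed minimal surfaces either. In view of these two facts, the results that we need take the following form.

\begin{theorem}[min-max theorem \cite{GJ,Jost}, see also \cite{Li,FS}]\label{thm_minmax}
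For every sweepout $\{\Sigma_s\}$ of $D$ there is a free boundary minimal disk $\Sigma\subset D$ with $|\Sigma|\leq\max_s|\Sigma_s|$.
\end{theorem}

\begin{theorem}[compactness \cite{FL}]\label{thm_compact}
The space of free boundary minimal disks in $D$ is compact in the smooth topology.
\end{theorem}

\begin{theorem}[mean-convex foliations \cite{HK}]\label{thm_fol}
Let $K$ be a side of a free boundary disk $\Sigma\subset D$ whose mean curvature vector is nowhere zero and points into $K$. Then $K$ has a smooth foliation by mean-convex free boundary disks, which starts at $\Sigma$ and shrinks to a point of $\partial D$. In particular, the areas of the leaves decrease from $|\Sigma|$ to zero.
\end{theorem}

Theorem \ref{thm_fol} is where the free boundary flow with surgery from \cite{H} enters our argument.

We also need two classical facts. By Huisken \cite{Huisken}, the mean curvature flow of $\partial D$ bounds smooth strictly convex bodies $\{D_t\}_{t\in[0,T)}$, which shrink to a point at the \emph{extinction time} $T=T(D)$. Moreover, the mean width $w=w(D)$ satisfies
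\begin{equation}\label{eq_urysohn}
\int_{\partial D}H_{\partial D}=4\pi w\qquad\textrm{and}\qquad w\geq 2R .
\end{equation}
The second relation is Urysohn's inequality. It holds for all convex bodies, with equality only for balls, see \cite{Schneider}.

\bigskip

\section{Optimal sweepouts and index one}

In this section, we show that the width is realized by a disk of index one. The arguments are those of \cite{MN,HK}, and we include them to obtain the precise statement that we need.

\begin{lemma}[optimal sweepout]\label{lem_opt}
For every free boundary minimal disk $\Sigma\subset D$ there is a sweepout $\{\Sigma_s\}$ with $\Sigma_0=\Sigma$ and $|\Sigma_s|<|\Sigma|$ for all $s\neq0$, whose normal velocity at $s=0$ is a positive first eigenfunction of $Q$.
\end{lemma}

\begin{proof}
Let $\varphi>0$ be a first eigenfunction, with eigenvalue $\lambda<0$. Thus
\begin{equation}
\Delta\varphi+|A|^2\varphi=-\lambda\varphi\ \ \textrm{on }\Sigma,\qquad \partial_\eta\varphi=\II(\nu,\nu)\varphi\ \ \textrm{on }\partial\Sigma .
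\end{equation}
Extend $\nu$ to a vector field on $D$ that is tangent to $\partial D$. For a $C^1$-small function $u$ on $\Sigma$, let $\Sigma[u]$ be the disk obtained by flowing each $x\in\Sigma$ along this field for time $u(x)$.

The inner product of $N$ with the unit normal of $\Sigma[u]$ is a smooth function of $x\in\partial\Sigma$, $u$ and $\nabla u$. It vanishes for $u=0$, and its linearization there is $-\partial_\eta u+\II(\nu,\nu)u$. By the implicit function theorem, $\Sigma[u]$ therefore has free boundary if and only if
\begin{equation}
\partial_\eta u=B(x,u,\partial_\tau u)\quad\textrm{on }\partial\Sigma,
\end{equation}
where $B$ is a smooth function with $B(x,z,p)=\II(\nu,\nu)z+O(z^2+p^2)$.

Fix a continuous linear operator $E:C^\infty(\partial\Sigma)\to C^\infty(\Sigma)$ such that $Eb=0$ and $\partial_\eta (Eb)=b$ on $\partial\Sigma$. Set
\begin{equation}
u_s=s\varphi+E\big(B(\cdot,s\varphi,s\partial_\tau\varphi)-s\partial_\eta\varphi\big).
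\end{equation}
Then $u_s=s\varphi+O(s^2)$ in every $C^k$-norm, the disks $\Sigma[u_s]$ have free boundary, and their mean curvature vector is $-s\lambda\varphi\nu+O(s^2)$. Hence, for some $\eps>0$ and all $0<|s|\leq\eps$, the mean curvature vector is nowhere zero and points away from $\Sigma$, and the area is strictly decreasing in $|s|$.

Now apply Theorem \ref{thm_fol} (mean-convex foliations) to the sides of $\Sigma[u_{\eps}]$ and $\Sigma[u_{-\eps}]$ that do not contain $\Sigma$. We concatenate the three families, and reparametrize them to be stationary to infinite order at the two junctions. This gives the desired sweepout.
\end{proof}

\begin{proposition}[realizing the width]\label{prop_width}
There is a free boundary minimal disk $\Sigma\subset D$ of index one with $|\Sigma|=W(D)$, and every free boundary minimal disk in $D$ has area at least $W(D)$.
\end{proposition}

\begin{proof}
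By Theorem \ref{thm_minmax} (min-max theorem) and Theorem \ref{thm_compact} (compactness) there is a free boundary minimal disk $\Sigma$ of least area, and $|\Sigma|\leq W(D)$. Lemma \ref{lem_opt} (optimal sweepout) gives the opposite inequality.

Suppose that $\Sigma$ has index at least two. Then there is an eigenfunction $\psi$ with negative eigenvalue that is orthogonal to the first eigenfunction $\varphi$. Extend $\psi\nu$ to a vector field on $D$ tangent to $\partial D$, and let $F_r$ be its flow. With $\{\Sigma_s\}$ as in Lemma \ref{lem_opt}, the function $(s,r)\mapsto|F_r(\Sigma_s)|$ has a critical point at the origin, and its Hessian there is diagonal with entries $Q(\varphi)<0$ and $Q(\psi)<0$. Hence, for some $\eps>0$ we have
\begin{equation}
|F_r(\Sigma_s)|<|\Sigma|\qquad\textrm{for all }(s,r)\in[-\eps,\eps]^2\setminus\{(0,0)\}.
\end{equation}
Choose a smooth function $\chi:(-1,1)\to[0,\eps]$, supported in $(-\eps,\eps)$, with $\chi(0)>0$. Then all slices of the sweepout $\{F_{\chi(s)}(\Sigma_s)\}$ have area less than $|\Sigma|=W(D)$. This contradicts the definition of the width.
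\end{proof}

\bigskip

\section{The boundary curvature estimate}

In this section, we prove Theorem \ref{thm_key}. We start with an eigenvalue estimate on the unit disk $\DD\subset\mathbb{C}$, in which all integrals are taken with respect to the Euclidean metric.

\begin{proposition}[eigenvalue estimate]\label{prop_eig}
Let $\omega\geq 0$ and $\mu>0$ be smooth functions on $\overline{\DD}$, and let $q\geq0$ be a smooth function on $\partial\DD$. Assume that:
\begin{enumerate}
\item[(a)] Either $\omega\equiv0$, or $\omega>0$ almost everywhere.
\item[(b)] Every round disk $U$ with $\overline{U}\subset\DD$ satisfies
\begin{equation}\label{eq_bol}
\Big(\int_{\partial U}\sqrt{\omega}\Big)^2\geq\Big(\int_U\omega\Big)\Big(4\pi-\int_U\omega\Big).
\end{equation}
\item[(c)] Every smooth function $f:\overline{\DD}\to\R$ with $\int_\DD f\mu=0$ satisfies
\begin{equation}\label{eq_form}
\int_\DD\left(|\nabla f|^2-2\omega f^2\right)-\int_{\partial\DD}qf^2\geq0 .
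\end{equation}
\end{enumerate}
Then
\begin{equation}
\int_\DD\omega+\int_{\partial\DD}q\leq 2\pi .
\end{equation}
\end{proposition}

Equality holds for the round metric on a spherical cap contained in a hemisphere, if $q$ corresponds to the geodesic curvature of the boundary. Related estimates for Robin eigenvalues with constant parameter can be found in \cite{FrL,LL}. Note that we assume no bound for $\int_\DD\omega$. To deal with this, we let the radial profile of the test function depend on its center. Profiles that depend on the center also appear in the work of Provenzano-Savo \cite{PS}.

\begin{proof}
Set $S=\int_\DD\omega$. For $a\in\DD$ and $r\in[0,1]$ let
\begin{equation}
m_a(\zeta)=\frac{\zeta-a}{1-\bar{a}\zeta},\qquad S_a(r)=\int_{\{|m_a|<r\}}\omega .
\end{equation}
We will compare $S_a$ with the area function of the round metric $\omega_c=4c^2(1+c^2|z|^2)^{-2}$, namely with
\begin{equation}
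\sigma_c(r)=\int_{\{|z|<r\}}\omega_c=\frac{4\pi c^2r^2}{1+c^2r^2}\qquad(c\geq0).
\end{equation}
We choose $c=c(a)$ and $r_0=r_0(a)$ as follows.
\begin{itemize}
\item If $S\leq2\pi$, let $r_0=1$, and let $c\in[0,1]$ be defined by $\sigma_c(1)=S$.
\item If $S>2\pi$, let $r_0\in(0,1)$ be defined by $S_a(r_0)=2\pi$, and let $c=1/r_0>1$.
\end{itemize}
In both cases $S_a(r_0)=\sigma_c(r_0)$. In the first case $c$ does not depend on $a$. In the second case $S_a$ is strictly increasing by (a), so $c(a)$ is continuous. Moreover, for each fixed $r<1$ the Euclidean area of $\{|m_a|<r\}$ tends to zero as $|a|\to1$, and hence so does $S_a(r)$. Thus in the second case $c(a)\to1$ as $|a|\to1$.

\begin{claim}[area comparison]\label{claim_area}
We have $S_a\leq\sigma_c$ on $[0,r_0]$ and $S_a\geq\sigma_c$ on $[r_0,1]$.
\end{claim}

\begin{proof}
This is a form of Dufresnoy's spherical Schwarz lemma \cite{Dufresnoy}. Let $L_a(r)$ be the integral of $\sqrt{\omega}$ over the circle $\{|m_a|=r\}$. In the coordinate $z=m_a(\zeta)$, the Cauchy-Schwarz inequality gives $L_a(r)^2\leq2\pi rS_a'(r)$. Together with \eqref{eq_bol} this yields
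\begin{equation}
2\pi r S_a'\geq S_a(4\pi-S_a)\qquad\textrm{on }(0,1).
\end{equation}
The function $\sigma_c$ satisfies the corresponding equality. Since $S_a$ and $\sigma_c$ agree at $r_0$, the claim follows by ODE comparison.
\end{proof}

Now consider the complex valued test functions
\begin{equation}
f_a=\frac{m_a}{1+c(a)^2|m_a|^2}.
\end{equation}

\begin{claim}[balancing]\label{claim_bal}
There is some $a\in\DD$ with $\int_\DD f_a\mu=0$.
\end{claim}

\begin{proof}
Since $|f_a|\leq1$, the map $V(a)=\int_\DD f_a\mu$ is continuous on $\DD$ by dominated convergence. If $a\to a_0\in\partial\DD$, then $m_a(\zeta)\to-a_0$ for every $\zeta\in\DD$, and $c(a)$ converges to a constant $c_\ast$ that does not depend on $a_0$. Hence $V$ extends continuously to $\overline{\DD}$, with
\begin{equation}
V(a_0)=-\frac{a_0}{1+c_\ast^2}\int_\DD\mu\qquad\textrm{for }a_0\in\partial\DD .
\end{equation}
This boundary map has winding number one, so $V$ has a zero in $\DD$.
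\end{proof}

Fix $a$ as in Claim \ref{claim_bal}. In the coordinate $z=m_a(\zeta)=re^{i\theta}$ we have $f_a=G(r)e^{i\theta}$, where
\begin{equation}
G(r)=\frac{r}{1+c^2r^2},\qquad G'(r)=\frac{1-c^2r^2}{(1+c^2r^2)^2}.
\end{equation}
This function satisfies $-\Delta_z f_a=2\omega_cf_a$. Indeed, for $c>0$ its real and imaginary part are first spherical harmonics in stereographic coordinates, and for $c=0$ they are linear. By conformal invariance of the Dirichlet energy and integration by parts we get
\begin{equation}
\int_\DD|\nabla f_a|^2=2\pi G(1)G'(1)+2\int_0^1G^2\sigma_c'\,dr .
\end{equation}
Moreover, $\int_\DD\omega|f_a|^2=\int_0^1G^2S_a'\,dr$, and $|f_a|=G(1)$ on $\partial\DD$. We apply \eqref{eq_form} to the real and the imaginary part of $f_a$ and add the results. This gives
\begin{equation}\label{eq_tested}
G(1)^2\Big(2\pi\frac{1-c^2}{1+c^2}-\int_{\partial\DD}q\Big)\geq2\int_0^1G^2(S_a-\sigma_c)'\,dr .
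\end{equation}
The integral on the right hand side equals
\begin{equation}
G(1)^2\big(S_a(1)-\sigma_c(1)\big)+\int_0^1(G^2)'(\sigma_c-S_a)\,dr .
\end{equation}
By our choice of $r_0$, the function $G$ is increasing on $[0,r_0]$ and decreasing on $[r_0,1]$. So both terms are nonnegative by Claim \ref{claim_area} (area comparison), and \eqref{eq_tested} yields
\begin{equation}
\int_{\partial\DD}q\leq2\pi\frac{1-c^2}{1+c^2}.
\end{equation}
If $S>2\pi$, then $c>1$ and the right hand side is negative, which contradicts $q\geq0$. Hence $S\leq2\pi$, and the right hand side equals $2\pi-\sigma_c(1)=2\pi-S$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_key}]
Parametrize $\Sigma$ by a conformal diffeomorphism from $\overline{\DD}$, so that the induced metric is $e^{2u}|d\zeta|^2$. Let $\varphi>0$ be a first eigenfunction of $Q$, and set
\begin{equation}
\omega=\tfrac12|A|^2e^{2u},\qquad q=\II(\nu,\nu)e^{u},\qquad \mu=\varphi e^{2u}.
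\end{equation}
We check the hypotheses of Proposition \ref{prop_eig} (eigenvalue estimate). We have $q>0$ by convexity. The left hand side of \eqref{eq_form} equals $Q(f)$, so (c) holds because $\Sigma$ has index one. Since $\Sigma$ is minimal, the Gauss map $\nu:\DD\to S^2$ is anticonformal and pulls back the round metric to $\omega|d\zeta|^2$. It is either constant or has isolated branch points, which gives (a).

To verify (b), let $s=\int_U\omega$ and $L=\int_{\partial U}\sqrt{\omega}$. We may assume that $0<s<4\pi$. Let $n(y)$ be the number of preimages in $U$ of $y\in S^2$ under the Gauss map. All regular preimages have the same orientation. Hence $\int_{S^2}n=s$, and the total variation of $n$ is at most the length $L$ of the curve $\nu|_{\partial U}$. Let $s_k$ be the area of $\{n\geq k\}$, so that $\sum_{k\geq1}s_k=s$. The coarea formula and the isoperimetric inequality on $S^2$ give
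\begin{equation}
L\geq\sum_{k\geq1}\sqrt{s_k(4\pi-s_k)}\geq\sum_{k\geq1}s_k\sqrt{\frac{4\pi-s}{s}}=\sqrt{s(4\pi-s)},
\end{equation}
which is (b). Thus Proposition \ref{prop_eig} applies, and yields
\begin{equation}\label{eq_normal}
\int_{\partial\Sigma}\II(\nu,\nu)\leq2\pi-\frac12\int_\Sigma|A|^2 .
\end{equation}

On the other hand, $\eta=N$ along $\partial\Sigma$, so the geodesic curvature of $\partial\Sigma$ in $\Sigma$ is $\II(\tau,\tau)$. The Gauss curvature of $\Sigma$ is $-\tfrac12|A|^2$. Hence the Gauss-Bonnet theorem gives
\begin{equation}\label{eq_tangent}
\int_{\partial\Sigma}\II(\tau,\tau)=2\pi+\frac12\int_\Sigma|A|^2 .
\end{equation}
Since $H_{\partial D}=\II(\tau,\tau)+\II(\nu,\nu)$, the theorem follows by adding \eqref{eq_normal} and \eqref{eq_tangent}.
\end{proof}

\bigskip

\section{Monotonicity of the width}

In this section, we estimate the width along the mean curvature flow $\{D_t\}_{t\in[0,T)}$ of the body $D_0=D$.

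\begin{theorem}[width monotonicity]\label{thm_mono}
The function $t\mapsto W(D_t)+4\pi t$ is nondecreasing on $[0,T)$. In particular,
\begin{equation}\label{eq_ext}
W(D)\leq4\pi T(D).
\end{equation}
\end{theorem}

\begin{proof}
Extend $H_{\partial D_t}N$ to a smooth time-dependent vector field $Y_t$ on $\R^3$ with compact support. The flow of $-Y_t$ gives diffeomorphisms between the bodies $D_t$, which map sweepouts to sweepouts. Their bi-Lipschitz constants tend to one as the times approach each other. Hence $t\mapsto W(D_t)$ is continuous.

Fix $t\in(0,T)$. By Proposition \ref{prop_width} (realizing the width) there is a free boundary minimal disk $\Sigma\subset D_t$ of index one with $|\Sigma|=W(D_t)$. Let $\{\Sigma_s\}$ be the sweepout through $\Sigma$ from Lemma \ref{lem_opt} (optimal sweepout). For small $\delta>0$ let $\Phi_\delta:D_t\to D_{t-\delta}$ be the above diffeomorphism, so that $\partial_\delta|_{\delta=0}\Phi_\delta=Y_t$. Expanding the Jacobian, and using that the areas $|\Sigma_s|$ are bounded, we get
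\begin{equation}\label{eq_expand}
|\Phi_\delta(\Sigma_s)|\leq|\Sigma_s|+\delta b(s)+C\delta^2,\qquad\textrm{where }\ b(s)=\int_{\Sigma_s}\mathrm{div}_{\Sigma_s}Y_t ,
\end{equation}
with $C$ independent of $s$. The function $b$ is bounded and continuous. Since $\Sigma$ is minimal and has free boundary, the divergence theorem and Theorem \ref{thm_key} (boundary curvature estimate) give
\begin{equation}
b(0)=\int_{\partial\Sigma}\langle Y_t,N\rangle=\int_{\partial\Sigma}H_{\partial D_t}\leq4\pi .
\end{equation}

Given $\eps>0$, choose $s_0>0$ such that $b(s)\leq4\pi+\eps$ for $|s|\leq s_0$. Since $\sup_{|s|\geq s_0}|\Sigma_s|<W(D_t)$, for $\delta$ small enough the right hand side of \eqref{eq_expand} is less than $W(D_t)$ whenever $|s|\geq s_0$. It follows that
\begin{equation}
W(D_{t-\delta})\leq W(D_t)+(4\pi+\eps)\delta+C\delta^2 .
\end{equation}
Thus the continuous function $W(D_t)+4\pi t$ has nonnegative lower left Dini derivative at every $t\in(0,T)$, and is therefore nondecreasing. Finally, $W(D_t)\to0$ as $t\to T$ by \eqref{eq_trivial}, which gives \eqref{eq_ext}.
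\end{proof}

As a first application we obtain a free boundary counterpart of the rigidity theorem of Marques-Neves \cite{MN}, with mean curvature in place of scalar curvature.

\begin{corollary}[mean curvature rigidity]\label{cor_H}
If $H_{\partial D}\geq2$, then $D$ contains a free boundary minimal disk with area $W(D)\leq\pi$ and boundary length at most $2\pi$. If $W(D)=\pi$, then $D$ is a unit ball.
\end{corollary}

\begin{proof}
The length bound follows from Proposition \ref{prop_width} (realizing the width) and Theorem \ref{thm_key} (boundary curvature estimate). Along the flow, the mean curvature of $\partial D_t$ satisfies $\partial_tH\geq\Delta H+\tfrac12H^3$. Hence $H\geq2(1-4t)^{-1/2}$, so $T\leq1/4$, and \eqref{eq_ext} gives $W(D)\leq\pi$.

Unless $H_{\partial D}\equiv2$, the strong maximum principle makes the lower bound for $H$ strict at positive times, which forces $T<1/4$. Thus $W(D)=\pi$ implies $H_{\partial D}\equiv2$, and then $D$ is a unit ball by Liebmann's theorem.
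\end{proof}

\bigskip

\section{Width-volume inequality and shortest fences}

In this last section, we prove our main theorems in quantitative form. For any convex body $D\subset\R^3$, with inradius $\rho$, mean width $w$ and volume radius $R$, we set
\begin{equation}
\mathcal{E}(D)=\frac{\pi}{3}\rho^2\Big(1-\frac{2R}{w}\Big)^3 .
\end{equation}
This quantity is continuous with respect to Hausdorff convergence of convex bodies. By Urysohn's inequality it is nonnegative, and vanishes only for balls.

\begin{theorem}[quantitative width-volume inequality]\label{thm_quant}
Every smooth strictly convex body $D\subset\R^3$ satisfies
\begin{equation}
W(D)\leq\pi R^2-\mathcal{E}(D).
\end{equation}
\end{theorem}

\begin{proof}
Let $R_t$ and $w_t$ be the volume radius and the mean width of $D_t$. By \eqref{eq_urysohn} we have $\tfrac{d}{dt}|D_t|=-4\pi w_t$, and therefore
\begin{equation}
\frac{d}{dt}R_t^2=-\frac{2w_t}{R_t}\leq-4 .
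\end{equation}
Since $R_t\to0$ as $t\to T$, this gives
\begin{equation}\label{eq_deficit}
R^2-4T=\int_0^T\Big(\frac{2w_t}{R_t}-4\Big)\,dt ,
\end{equation}
where the integrand is nonnegative.

To bound the integral from below, place the origin at the center of a ball of radius $\rho$ contained in $D$. Comparison with shrinking spheres gives $T\geq\rho^2/4$. For $x\in D$ and $0<t<\rho^2/4$, by convexity $D$ contains the ball with center $(1-2\sqrt{t}/\rho)x$ and radius $2\sqrt{t}$. Comparing with shrinking spheres again, we see that $D_t$ contains its center. Hence
\begin{equation}
\big(1-2\sqrt{t}/\rho\big)D\subseteq D_t\subseteq D,
\end{equation}
and in particular $w_t\geq(1-2\sqrt{t}/\rho)w$ and $R_t\leq R$.

Set $\gamma=1-2R/w\in[0,1)$ and $t_1=\gamma^2\rho^2/4<T$. For $t\leq t_1$ we obtain
\begin{equation}
\frac{2w_t}{R_t}-4\geq\frac{2w}{R}\Big(\gamma-\frac{2\sqrt{t}}{\rho}\Big)\geq4\Big(\gamma-\frac{2\sqrt{t}}{\rho}\Big).
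\end{equation}
The integral of the right hand side over $[0,t_1]$ is $\gamma^3\rho^2/3$. So \eqref{eq_deficit} yields $4\pi T\leq\pi R^2-\mathcal{E}(D)$, and the assertion follows from Theorem \ref{thm_mono} (width monotonicity).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} and Theorem \ref{thm_fence}]
Let $D$ be any convex body, and let $0<v<|D|$. Choose smooth strictly convex bodies $D^j\supseteq D$ that converge to $D$ in the Hausdorff sense. For every sweepout $\{\Sigma_s\}$ of $D^j$, the function $s\mapsto|K_s\cap D|$ is continuous, with limits $0$ and $|D|$ at the two ends. So it takes the value $v$ at some $s$, and the perimeter of $K_s\cap D$ in $\mathrm{Int}(D)$ is at most $|\Sigma_s|$. Hence $I_D(v)\leq W(D^j)$. Applying Theorem \ref{thm_quant} (quantitative width-volume inequality) to $D^j$ and letting $j\to\infty$, we conclude that
\begin{equation}\label{eq_profile}
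I_D(v)\leq\pi R^2-\mathcal{E}(D)\qquad\textrm{for all }0<v<|D| .
\end{equation}

Theorem \ref{thm_quant} and \eqref{eq_profile} give the inequalities in both theorems, and show that they are strict unless $D$ is a ball. For a ball, the equatorial disks are bisecting fences of least area \cite{BS}. Thus $\pi R^2=I_D(|D|/2)\leq W(D)$, and equality holds in both theorems. Finally, the minimal disk in Theorem \ref{thm_main} is provided by Proposition \ref{prop_width} (realizing the width).
\end{proof}

We conclude with the application to relative isoperimetric constants. For $\alpha\in[2/3,1]$ let
\begin{equation}
c_\alpha(D)=\inf_{0<v<|D|}\frac{I_D(v)}{\min(v,|D|-v)^\alpha}.
\end{equation}
Then $c_{2/3}$ is the best constant in the relative isoperimetric inequality, and $c_1$ is the relative Cheeger constant. Equivalently, $c_1$ is the best constant in the Poincar\'e inequality
\begin{equation}
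c_1(D)\,\inf_{k\in\R}\int_D|f-k|\leq\int_D|\nabla f| .
\end{equation}

\begin{corollary}[sharp relative isoperimetric constants]\label{cor_cheeger}
For every $\alpha\in[2/3,1]$, balls are the only maximizers of $c_\alpha$ among convex bodies in $\R^3$ of given volume. In particular, $c_1(D)\leq\tfrac{3}{2R}$.
\end{corollary}

\begin{proof}
Let $B$ be a ball with $|B|=|D|$. The function $I_B^{3/2}$ is concave \cite{Kuwert}, and symmetric about $|B|/2$. So the infimum that defines $c_\alpha(B)$ is attained at $v=|B|/2$. By Theorem \ref{thm_fence} (longest shortest fence) we get
\begin{equation}
c_\alpha(D)\leq\frac{I_D(|D|/2)}{(|D|/2)^\alpha}\leq\frac{\pi R^2}{(|B|/2)^\alpha}=c_\alpha(B),
\end{equation}
and the second inequality is strict unless $D$ is a ball.
\end{proof}

\bigskip

\end{document}
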